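# Lagrangian Spheres and Symplectic Monodromy of the Mirror Quintic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The monodromy group of the mirror quintic family has infinite index in $Sp_4(\mathbf Z)$. We prove that, for a non-empty open cone of Kähler classes, the symplectomorphisms of the mirror quintic induce all of $Sp_4(\mathbf Z)$ on the third homology. Consequently every primitive homology class, and twice every primitive class, contains an embedded Lagrangian sphere. One of these spheres is homologous to the vanishing torus at the large complex structure limit, and hence to no vanishing cycle. The proof rests on Lagrangian spheres lying over an explicit tropical conic.

### Table of Contents

- §0. Introduction — Background and motivation
- §1. Statements of the results
- §2. Lagrangian lifts and Proof of Theorem 1.6
- §3. A tropical conic and Proof of Proposition 1.7
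- §4. Transvections and Proofs of Theorems 1.3 and 1.4

## §0. Introduction — Background and motivation

Theorems 1.3 and 1.4 are the principal statements of this paper. Their geometric input is Theorem 1.6 and Proposition 1.7.

The mirror quintic $X$ moves in a one-parameter family. Parallel transport in this family gives symplectomorphisms of $X$, which generate a subgroup $\Gamma\subset Sp_4(\mathbf Z)$ on $H_3(X)$. Brav and Thomas [BT] proved that $\Gamma\cong\mathbf Z*\mathbf Z/5$. Thus $\Gamma$ is *thin*: it is Zariski dense but has infinite index. To see how much of this is visible from the symplectic structure alone, one has to solve two problems:

a) find the automorphisms of $H_3(X)$ induced by symplectomorphisms;

b) find the classes in $H_3(X)$ which contain a Lagrangian sphere.

López Garcia [LG] studied b) through the $\Gamma$-orbit of the vanishing cycle. Problem b) is closely tied to Donaldson's question [Do2] whether every Lagrangian sphere is a vanishing cycle, which Greer [Gr] answered negatively on certain rigid Calabi–Yau threefolds. For hypersurfaces in $\mathbf P^4$, Randal-Williams [RW] asked whether symplectomorphisms give more mapping classes than monodromy does, and whether they preserve the mod 2 quadratic form which monodromy preserves.

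The closest earlier work is that of Mak and Ruddat [MR]. They lift tropical curves to Lagrangians, and obtain hundreds of disjoint homologous Lagrangian spheres in a mirror quintic from tropical lines. Such spheres are the natural input for the arithmeticity criterion of Singh and Venkataramana [SV]. They cannot give the whole symplectic group, however, because twists in lifts of lines preserve a quadratic form mod 2 (see the Remark in §4).

We first show that for a non-empty open cone of Kähler classes the answer to a) is all of $Sp_4(\mathbf Z)$ (**Theorem 1.3**). Next we solve b), for the same Kähler classes, for all homology classes of divisibility one or two (**Theorem 1.4**). We make no claim about Kähler classes outside this cone.

For the proof we lift a tropical *conic*. The lifting follows [MR], [Ma] and [Mi], with a cut-off of small monomials as in Abouzaid [Ab]. We carry it out directly, because we need to wind the legs of the lift and to follow it around the large complex structure limit (**Theorem 1.6**). Finally, we exhibit a conic whose lift is a sphere (**Proposition 1.7**). Under mirror symmetry these spheres should correspond to line bundles on a conic in the quintic, but mirror symmetry is not used in the proofs.

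## §1. Statements of the results

### (1-1) The mirror quintic and its monodromy group

Consider the toric fourfold
$$P=\mathbf P^4/(\mathbf Z/5)^3=\{y_0y_1y_2y_3y_4=y^5\}\subset\mathbf P^5 .$$
Its cocharacter lattice is $\{\nu\in\mathbf Z^5: 5\mid\sum\nu_j\}/\mathbf Z(1,1,1,1,1)$. Its fan consists of the cones over the proper faces of the simplex
$$\Delta=\{\nu\in\mathbf R^5_{\ge0}:\textstyle\sum\nu_j=5\}.$$
A lattice point $\nu\in\partial\Delta$ is the valuation with $\operatorname{ord}y_j=\nu_j$ and $\operatorname{ord}y=1$.

The lines $\nu_j\in\mathbf Z$ cut each two-dimensional face of $\Delta$ into 25 triangles. These *standard triangulations* define a crepant resolution $\pi:Y^\circ\to P^\circ$ of the complement $P^\circ$ of the five torus fixed points. For $a\in(\mathbf C^*)^5$ put
$$X_a=\pi^{-1}\{y=a_0y_0+\dots+a_4y_4\}.$$
Up to the torus action, $X_a$ depends only on $z=a_0\cdots a_4$. For $z\ne5^{-5}$ it is a smooth projective Calabi–Yau threefold, the *mirror quintic* [Ba].

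Write $X_t$ for the member $a=(t,\dots,t)$, and let $X=X_t$ with $0<t<1/5$. Put $H=H_3(X,\mathbf Z)/\text{torsion}$; we identify these groups along the interval. The positive real locus of $X$ is a 3-sphere, which shrinks to the node of $X_{1/5}$. We denote its class by $S$. Let $T$ be the monodromy of the loop $z=e^{i\alpha}t^5$, $0\le\alpha\le2\pi$. For $v\in H$ let $\tau_v(x)=x+\langle x,v\rangle v$, where $\langle\ ,\ \rangle$ is the intersection form.

**Theorem 1.1** ([COGP], see also [DM]; [BT]). *The lattice $H$ has rank four, and the monodromy group $\Gamma\subset Sp(H)$ is generated by $T$ and $\tau_S$. Moreover:*

1) *$(T-1)^4=0$ and, after fixing the sign of the intersection form, $\langle S,TS\rangle=5$ and $\langle S,T^2S\rangle=15$;*

2) *$\Gamma\cong\mathbf Z*\mathbf Z/5$.* ∎

The classes of the vanishing cycles of the family form the set $\pm\Gamma\cdot S$.

### (1-2) The symplectic monodromy group

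**Definition 1.2.** For a Kähler form $\omega$ on $X$, the *symplectic monodromy group* $\Gamma(X,\omega)$ is the image of $\operatorname{Symp}(X,\omega)$ in $Sp(H)$.

**Theorem 1.3 (Main Theorem 1).** *There is a non-empty open subcone $\mathcal U$ of the Kähler cone of $X$ such that*
$$\Gamma(X,\omega)=Sp(H)\cong Sp_4(\mathbf Z)$$
*for every Kähler form $\omega$ with $[\omega]\in\mathcal U$. Every element is induced by a product of Dehn twists in Lagrangian spheres and their inverses. The closure of $\mathcal U$ contains the pull-back of the hyperplane class of $P$.*

**Theorem 1.4 (Main Theorem 2).** *Let $\omega$ be a Kähler form with $[\omega]\in\mathcal U$.*

1) *For every primitive $v\in H$, both $v$ and $2v$ are represented by embedded Lagrangian spheres.*

2) *If moreover $(T-1)^2v=0$, then these spheres are not homologous to any vanishing cycle of the family. This applies in particular to the $T$-invariant primitive class, which is the class of the vanishing torus at $z=0$.*

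### (1-3) Tropical trees and their lifts

Let $\mathcal A$ be the set of lattice points on the two-dimensional faces of $\Delta$. A *height function* is a function $h:\mathcal A\to\mathbf Q$ whose lower convex hull over each two-dimensional face induces the standard triangulation.

Put $N=\mathbf Z^4/\mathbf Z(1,1,1,1)$, with standard generators $e_1,\dots,e_4$. Its dual is $M=\{m\in\mathbf Z^4:\sum m_j=0\}$, and we write the pairing as $m\cdot n$. For $1\le i\le4$ put
$$\mathcal A_i=\{\nu\in\mathcal A:\nu_0=\nu_i=0\}.$$
For $u\in N_{\mathbf R}$, the function
$$\nu\longmapsto\nu\cdot u+h(\nu)\qquad(\nu\in\mathcal A_i)\tag{1.1}$$
is well defined up to an additive constant. It does not change when $u$ moves in the direction $e_i$.

**Definition 1.5.** A *tropical tree of degree $d$* is an embedded trivalent tree $C\subset N_{\mathbf R}$, with straight edges of rational slope, satisfying two conditions:

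1) its unbounded edges, called *legs*, are $d$ rays in each of the directions $e_1,\dots,e_4$;

2) at each vertex, the three outgoing primitive vectors sum to zero and span a primitive sublattice of rank two.

The tree is *adapted to $h$* if, on every leg of direction $e_i$, the function (1.1) attains its minimum at exactly two points $\nu,\nu'$. These points are then joined by an edge of the standard triangulation. We call $\pm(\nu-\nu')\in e_i^\perp\subset M$ the *meridian* of the leg.

An adapted tree determines a closed 3-manifold $L(C)$. Let $K=M_{\mathbf R}/M$. For a primitive $n\in N$, let $K_n\subset K$ be the 2-torus on which the character $n$ is trivial, so that $H_1(K_n)=n^\perp$. Glue the following pieces along their boundary tori:

- over a bounded edge of direction $n$, the product of $K_n$ with an interval;
- over a vertex with directions $n,n',n''$, the product of a pair of pants with the circle $K_n\cap K_{n'}$, whose boundary tori are $K_n,K_{n'},K_{n''}$;
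- over a leg of direction $e_i$, a solid torus with boundary $K_{e_i}$ in which the meridian of the leg bounds a disc.

The vertex piece is made precise in (2-3). It comes with a map to $K$ which identifies its boundary tori with translates of $K_n,K_{n'},K_{n''}$.

In (2-1) we attach to $h$ and a large integer $A$ a toric Kähler form $\omega_A$ on $Y^\circ$.

**Theorem 1.6.** *Let $C$ be a tropical tree of degree $d$ adapted to $h$, and let $A$ be sufficiently large. Then there is a class $F\in H$ with $TF=F$ and $\langle S,F\rangle=1$, and there are oriented embedded Lagrangians $L_k\subset(X,\omega_A)$, $k\in\mathbf Z$, diffeomorphic to $L(C)$, such that*
$$\langle S,L_k\rangle=k,\qquad [L_k]=[L_0]+kF,\qquad T[L_k]=[L_k]+dF.$$

**Proposition 1.7.** *There exist a height function $h$ and a tropical tree $C$ of degree two, adapted to $h$, such that $L(C)$ is diffeomorphic to $S^3$.*

## §2. Lagrangian lifts and Proof of Theorem 1.6

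### (2-1) Kähler forms and moment maps

Put $\ell_\nu(\mu)=\nu\cdot\mu+h(\nu)$ for $\mu\in\mathbf R^5$. Fix a large integer $A_0$, and let $Y$ be the projective toric variety of the polytope
$$\{\mu\in\mathbf R^5:\ \textstyle\sum\mu_j=A_0,\ \ \ell_\nu(\mu)\ge0\ \ (\nu\in\mathcal A)\}.$$
At each point of this polytope some $\mu_k$ is at least $A_0/5$, and all $\mu_j$ are bounded below independently of $A_0$. So $\ell_\nu$ can vanish there only if $\nu_k=0$. Hence the fan of $Y$ refines that of $P$. On each two-dimensional face it induces the regular subdivision of $h$, which is the standard one. Thus $\pi$ extends to $\pi:Y\to P$, and $Y^\circ=\pi^{-1}(P^\circ)$. The toric divisors of $Y$ are the $D_\nu$, $\nu\in\mathcal A$.

Let $\omega_Y$ be a multiple of the Fubini–Study form of a monomial embedding of $Y$, whose moment map $\mu_Y$ has the above polytope as its image. Let $\omega_P$ be the Fubini–Study form on $P$, normalized so that the image of $\mu_P$ is $\{\mu_j\ge0,\ \sum\mu_j=1\}$. The $j$-th component of $\mu_P$ vanishes exactly where $y_j=0$. For an integer $A\ge1$ put
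$$\omega_A=A\,\pi^*\omega_P+\omega_Y,\qquad \mu=A\,\mu_P\circ\pi+\mu_Y .$$
The function $\ell_\nu\circ\mu$ is non-negative and vanishes exactly on $D_\nu$.

By Moser's theorem the manifolds $(X_t,\omega_A)$, $0<t<1/5$, are all symplectomorphic, compatibly with the identification of their homology. We may therefore take $t$ as small as we please. Complex conjugation reverses $\omega_A$, so the positive real sphere is Lagrangian.

On $U=\pi^{-1}\{y_0\ne0\}$ we have the regular functions
$$w_j=y_j/y_0\quad(1\le j\le4),\qquad\chi=y/y_0,\qquad\chi^5=w_1w_2w_3w_4,$$
and $X_t\cap U=\{\chi=t(1+w_1+w_2+w_3+w_4)\}$. The kernel of $\chi$ in the compact torus is $K$, on which $w_j$ is the character $e_j$. The moment map of $K$ is
$$u=(\mu_1,\dots,\mu_4)\bmod(1,1,1,1):\ Y\to N_{\mathbf R}.$$
Let $\Omega$ be the interior of $u(Y)$. It contains any given compact set once $A$ is large.

On an orbit of a complex subtorus in the open torus, the moment map of the subtorus is the gradient of a strictly convex function of the logarithms of the absolute values. Its image is the interior of the projected polytope [At]. This gives two facts.

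**(T1)** The moment map and the arguments identify $\{\chi=t\}$ with $\Omega\times K$, carrying the standard form $du\wedge d\theta$. On $\{\chi=t\}$, the function $|w_i|$ strictly increases when $u$ moves in the direction $e_i$.

**(T2)** Let $\lambda$ be a line parallel to $e_i$ which meets $\Omega$. For $(c,w)\in(\mathbf C^*)^2$, the set $\{\chi=c,\ w_i=w,\ u\in\lambda\}$ is a single $K_{e_i}$-orbit, and it depends smoothly on $(c,w)$.

### (2-2) Cutting off the small monomials

Let $Q=\{\sum|w_j|\le3\}\subset U$, a compact set. Fix a smooth function $\beta$ of $|w_1|^2,\dots,|w_4|^2$ with $0\le\beta\le1$, equal to $1$ where $\sum|w_j|\le2$ and supported where $\sum|w_j|<3$.

For a small $\epsilon>0$, choose $0<\delta<\epsilon$ and a smooth function $\rho:[0,\infty)\to[0,1]$ with
$$\rho=0\ \text{ on }[0,\delta],\qquad\rho=1\ \text{ on }[\epsilon,\infty),\qquad|r\rho'(r)|\le\epsilon .$$
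For $s\in[0,1]$ and $\alpha\in\mathbf R/2\pi\mathbf Z$, put $(\kappa_1,\dots,\kappa_4)=(e^{i\alpha},1,1,1)$ and
$$g=1+\sum_{j=1}^4\kappa_j\bigl(1-s\beta\,(1-\rho(|w_j|))\bigr)w_j .$$
Define $X^{s,\alpha}\subset Y$ to be $\{\chi=tg\}$ in $U$, and to agree with $X_{(t,te^{i\alpha},t,t,t)}$ outside $Q$. It lies in $Y^\circ$, because $\chi=0$ and $g=1$ over the fixed point $w=0$.

**Lemma 2.1.** *If $\epsilon$ is sufficiently small, then $X^{s,\alpha}$ is a compact symplectic submanifold of $(Y^\circ,\omega_A)$ for all $s$ and $\alpha$, all $A\ge1$ and all $0<t<1/5$.*

*Proof.* Only points of $Q$ need to be examined. We measure norms with $\omega_A/A$, which lies between $\pi^*\omega_P$ and $\pi^*\omega_P+\omega_Y$. By the lower bound, the forms $dw_j$ are bounded on $Q$ independently of $A$. By the upper bound, so is the holomorphic toric vector field $\xi$ defined by $\xi w_j=w_j$ and $\xi\chi=\frac45\chi$.

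The conditions on $\rho$ give $\bar\partial g=O(\epsilon)$ and $\partial g(\xi)=g-1+O(\epsilon)$. Put $\sigma=\chi-tg$. At a zero of $\sigma$ in $Q$ we obtain
$$\partial\sigma(\xi)=t\left(1-\tfrac15g+O(\epsilon)\right),\qquad|\bar\partial\sigma|=t\,O(\epsilon).$$
Since $|g|\le4$ on $Q$, it follows that $|\bar\partial\sigma|<|\partial\sigma|$ for small $\epsilon$. This inequality implies that the zero set is smooth and symplectic [Do1]. ∎

Fix such an $\epsilon<1/3$, and with it $\delta$ and $\rho$. By Moser's theorem, $X^{1,0}$ is symplectomorphic to $X^{0,0}=X_t$, and the family $X^{1,\alpha}$ has monodromy $T$.

The positive real locus of $X^{s,0}$ is open in the fixed locus of conjugation. It is also closed, because $X^{s,0}$ misses the boundary of the positive orthant. So these loci form an isotopy, and the positive real locus of $X^{1,0}$ represents $S$.

In the region where $|w_j|<\delta$ for $j\ne i$ and $\sum|w_j|\le2$, the equation of $X^{1,\alpha}$ is
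$$\chi=t\bigl(1+\kappa_i\rho(|w_i|)w_i\bigr).\tag{2.1}$$
If also $|w_i|<\delta$, it is simply $\chi=t$.

Choose a point $u_0$ in the interior of each leg of $C$, and call the compact subtree bounded by these points the *core*. Let $B\subset N_{\mathbf R}$ be a closed ball containing the core in its interior.

**Lemma 2.2.** *Let $A$ be sufficiently large and $t$ sufficiently small. Let $p\in U$ satisfy $|\chi(p)|\le2t$.*

1) *If $u(p)\in B$, then $|w_j(p)|<\delta/2$ for all $j$.*

2) *If $u(p)$ lies on a leg of direction $e_i$ and $|w_i(p)|\le1$, then $|w_j(p)|<\delta/2$ for $j\ne i$.*

*Proof.* Otherwise there is a sequence of counterexamples $p_n$ with $A_n\to\infty$ and $t_n\to0$. We may assume that $\pi(p_n)$ converges to a point $p\in P$. Since $\mu_Y$ is bounded, the image of $\mu_P(p)$ in $N_{\mathbf R}$ is $0$ in case 1), and lies in $\mathbf R_{\ge0}e_i$ in case 2). Hence the last four components of $\mu_P(p)$ are $(c,c,c,c)+c'e_i$ with $c,c'\ge0$, and $c'=0$ in case 1).

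If $c>0$, then $y_1y_2y_3y_4\ne0$ at $p$, which contradicts $\chi^5=y_1y_2y_3y_4/y_0^4\to0$. So $c=0$. In case 1) this gives $y_1=\dots=y_4=0$ and $y_0\ne0$ at $p$. In case 2) it gives $y_j=0$ for $j\ne0,i$, and then $|y_i|\le|y_0|$ forces $y_0\ne0$. In both cases the relevant $w_j(p_n)$ tend to zero, a contradiction. ∎

We now fix $A$ and $t$ as in Lemma 2.2, with $B\subset\Omega$. By (T1) and Lemma 2.2, 1), every $X^{1,\alpha}$ contains the same copy of $B\times K$.

### (2-3) Construction of the Lagrangian

*Step 1: vertices* (cf. [Ma], [Mi]). Write $\log z_j=x_j+i\phi_j$. The curve $1+z_1+z_2=0$ in $(\mathbf C^*)^2$ is Lagrangian for
$$\operatorname{Im}(d\log z_1\wedge d\log z_2)=dx_1\wedge d\phi_2-dx_2\wedge d\phi_1 .$$
This is the standard form on $\mathbf R^2\times T^2$ in the coordinates $u=x$, $\theta=(\phi_2,-\phi_1)$.

Each end of the curve is asymptotic to a Lagrangian cylinder $\{u\in\mathbf R_{>0}n,\ n(\theta)=\text{const}\}$, and is the graph of an exponentially decaying closed 1-form over this cylinder. Such a form has an exponentially decaying primitive. Cutting off the primitive gives an embedded Lagrangian pair of pants with cylindrical ends. By rescaling $u$, we make the non-cylindrical part project to an arbitrarily small neighbourhood of the origin.

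At a vertex of $C$, split $N=\mathbf Z^2\oplus\mathbf Z$ so that the three directions become those of this model. Then take the product of the pair of pants with the remaining circle. This is the vertex piece of $L(C)$, realized as a Lagrangian in $B\times K$.

*Step 2: bounded edges.* Over a segment $u=u_1+sn$, the set $\{n(\theta)=\vartheta(s)\}$ is Lagrangian for any smooth function $\vartheta$. Indeed, it is a one-parameter family of $K_n$-orbits in a level set of the moment map of $K_n$. With suitable functions $\vartheta$ these sets join the vertex pieces. We obtain a compact embedded Lagrangian over a small neighbourhood of the core, with one boundary torus over each point $u_0$.

*Step 3: legs.* First let $\alpha=0$. Consider a leg of direction $e_i$, contained in the line $\lambda$. Let $r_0<\delta$ be the value of $|w_i|$ on $\{u_0\}\times K$. Choose a smooth function $\vartheta:[r_0,1]\to\mathbf R$, constant near both ends, such that $\vartheta(r_0)$ is an argument of $w_i$ on the boundary torus and $\vartheta(1)\in\pi+2\pi\mathbf Z$. For $r_0\le r<1$, (T2) gives a torus
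$$O_r=\bigl\{w_i=re^{i\vartheta(r)},\ \ \chi=t(1+\rho(r)w_i),\ \ u\in\lambda\bigr\}.$$

Write $u(O_r)=u_0+s(r)e_i$. By (T1), $s(r)>0$ for $r$ slightly greater than $r_0$. If $s(r)=0$, then Lemma 2.2, 1) gives $r<\delta$, so $\chi=t$ on $O_r$ and $r=r_0$. Hence $s(r)>0$ for all $r>r_0$, and $O_r$ lies over the leg.

By Lemma 2.2, 2) and (2.1), $O_r$ lies in $X^{1,0}$. As in Step 2, the union of the $O_r$ is Lagrangian. It smoothly continues the Lagrangian over the core.

*Step 4: closing up the legs.* The tori $O_r$ stay in the compact set $Q$. Let $p$ be a limit point as $r\to1$. Then $\chi(p)=0$, $w_i(p)=-1$, $|w_j(p)|\le\delta/2$ for $j\ne i$, and $u(p)$ lies on the leg.

Every toric divisor through $p$ is indexed by a point of $\mathcal A_i$, because $y_0y_i\ne0$ at $p$. That point minimizes (1.1), because its function $\ell\circ\mu$ vanishes at $p$ while all the others are non-negative. Let $\nu,\nu'$ be the two minimizers. Since $\ell_\nu\circ\mu=\ell_{\nu'}\circ\mu$ over the leg, $p$ lies on both $D_\nu$ and $D_{\nu'}$, and on no other toric divisor.

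The cone spanned by $\nu,\nu'$ gives a chart $\mathbf C^2\times(\mathbf C^*)^2$ with monomial coordinates $(v,v',\zeta,w_i)$ such that $\chi=vv'$. The torus $K_{e_i}$ is the product of two circles: one rotates $\zeta$, and the other, of class $\nu-\nu'$, rotates $v$ and $v'$ in opposite directions. Near the circle $K_{e_i}\cdot p$, the manifold $X^{1,0}$ is $\{vv'=t(1+w_i)\}$, with coordinates $(v,v',\zeta)$.

The function $\ell_\nu\circ\mu$ is the Hamiltonian of the rotation of $v$ and vanishes on $\{v=0\}$. Therefore $\ell_\nu\circ\mu=f|v|^2$ with $f$ smooth and positive, and similarly $\ell_{\nu'}\circ\mu=f'|v'|^2$. Let $\mu_\zeta$ be the Hamiltonian of the rotation of $\zeta$. The conditions $u\in\lambda$ and $vv'\in\mathbf R_{\ge0}$ are then equivalent to
$$\sqrt{f'}\,v'=\sqrt f\,\bar v,\qquad\mu_\zeta=\mu_\zeta(p).$$

Since $\partial\mu_\zeta/\partial|\zeta|\ne0$ along the circle, the implicit function theorem shows that near the circle these equations define a smooth solid torus with coordinates $(v,\arg\zeta)$. By the uniqueness in (T2), it is the union of the circle and of the $O_r$ with $r$ close to $1$. Its meridian is $\nu-\nu'$.

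Different legs of $C$ are disjoint beyond the points $u_0$. We have therefore constructed a closed embedded Lagrangian $L\subset X^{1,0}$ diffeomorphic to $L(C)$. The same construction works in $X^{1,\alpha}$ if we require $\vartheta(1)\in\pi-\alpha+2\pi\mathbf Z$ on the legs of direction $e_1$.

### (2-4) Proof of Theorem 1.6

Let $F$ be the class of a torus $\{u\}\times K$ with $u$ in the interior of $B$. This torus lies in every $X^{1,\alpha}$, so $TF=F$. It meets the positive real locus transversally in the single point $\theta=0$. We orient it so that $\langle S,F\rangle=1$.

Orient $L$, and identify $H_2(K)$ with $N$ by Poincaré duality. The three oriented boundary tori of a vertex piece have classes $\pm n,\pm n',\pm n''$, where $n,n',n''$ are the outgoing directions. These classes sum to zero, and the only linear relation among the directions is $n+n'+n''=0$. So the three signs agree. The signs at adjacent vertices also agree, because both the outgoing direction and the boundary orientation are reversed along an edge. Hence there is one sign $\eta$ such that, on every leg of direction $e_i$, the boundary torus of the core has class $\eta e_i$.

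The isotopy class of the solid torus over a leg depends only on the end value $\vartheta(1)$. Suppose we increase $\vartheta(1)$ by $2\pi$. We may perform the extra turn close to $r_0$, inside $B\times K$. There the boundary torus sweeps out $K$ exactly once. By the preceding paragraph, $[L]$ changes by $\pm F$, with a sign which does not depend on the leg.

Now let $\alpha$ run from $0$ to $2\pi$. This decreases $\vartheta(1)$ by $2\pi$ on each of the $d$ legs of direction $e_1$, and changes nothing else. Hence $T[L]=[L]\pm dF$, and we choose the orientation of $L$ so that the sign is positive.

By varying $\vartheta(1)$ on a single leg, we realize all the classes $[L]+kF$ by Lagrangians diffeomorphic to $L(C)$. We index them by their intersection number with $S$ and transport them to $X$ by Moser's theorem. ∎

## §3. A tropical conic and Proof of Proposition 1.7

### (3-1) The tree

Join consecutively the six points
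$$V_1=(0,0,0,0),\qquad V_2=(-1,-1,0,0),\qquad V_3=(-2,-2,-1,0),$$
$$V_4=(-4,-3,-2,0),\qquad V_5=(-5,-3,-2,0),\qquad V_6=(-6,-4,-2,0)$$
of $N_{\mathbf R}$. Attach eight legs as in Table 1, and call the result $C_0$. In the table, $m_k$ is the meridian which we shall arrange for the $k$-th leg, and $n_k\in N$ is the sum of the directions of the first $k$ legs. The last two columns are explained in (3-3).

| $k$ | vertex | direction $e_{i_k}$ | $m_k$ | $n_k$ | $(\hat m_{k-1}\cdot e_{i_k},\ m_k\cdot n_{k-1})$ | $\hat m_k$ |
|---|---|---|---|---|---|---|
| 1 | $V_1$ | $e_1$ | $(0,1,0,-1)$ | $(1,0,0,0)$ | | $(0,1,0,-1)$ |
| 2 | $V_1$ | $e_2$ | $(0,0,1,-1)$ | $(1,1,0,0)$ | $(1,0)$ | $(0,0,1,-1)$ |
| 3 | $V_2$ | $e_3$ | $(-1,0,0,1)$ | $(1,1,1,0)$ | $(1,-1)$ | $(-1,0,1,0)$ |
| 4 | $V_3$ | $e_1$ | $(0,1,-1,0)$ | $(2,1,1,0)$ | $(-1,0)$ | $(0,-1,1,0)$ |
| 5 | $V_4$ | $e_4$ | $(1,-1,0,0)$ | $(1,0,0,0)$ | $(0,1)$ | $(0,1,-1,0)$ |
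| 6 | $V_5$ | $e_2$ | $(0,0,1,-1)$ | $(1,1,0,0)$ | $(1,0)$ | $(0,0,1,-1)$ |
| 7 | $V_6$ | $e_3$ | $(-1,0,0,1)$ | $(1,1,1,0)$ | $(1,-1)$ | $(-1,0,1,0)$ |
| 8 | $V_6$ | $e_4$ | $(1,-1,0,0)$ | $0$ | | |

**Table 1.** The legs of the conic.

We have $V_k-V_{k-1}=-n_k$ for $2\le k\le6$, and $n_7=-e_4$. So for $2\le k\le7$ the outgoing directions at $V_{k-1}$ are $n_{k-1}$, $e_{i_k}$ and $-n_k$. They sum to zero. They span a primitive sublattice of rank two, because each pair in the sixth column contains an entry $\pm1$.

The tree is embedded. To see this, normalize the fourth coordinate to be zero, so that $e_4=(-1,-1,-1)$. The first coordinate strictly decreases along the path $V_1\cdots V_6$. With $s>0$, the open legs are
$$(s,0,0),\quad(0,s,0),\quad(-1,-1,s),\quad(s-2,-2,-1),\quad(-4-s,-3-s,-2-s),$$
$$(-5,s-3,-2),\quad(-6,-4,s-2),\quad(-6-s,-4-s,-2-s).$$
They are disjoint from each other and from the path.

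We can deform $C_0$ by putting $V_1=(x_1,x_2,x_3,0)$ and $V_k=V_{k-1}-b_kn_k$. The values of $m_1,\dots,m_8$ on the corresponding legs become
$$x_2,\qquad x_3,\qquad b_2-x_1,\qquad x_2-x_3-b_2,\qquad x_1-x_2-b_4,\qquad x_3-b_3-b_4,$$
$$b_2+b_3+2b_4+b_5+b_6-x_1,\qquad x_1-x_2-b_4-b_5.\tag{3.1}$$
These eight numbers determine successively $x_2,x_3,b_2,x_1,b_4,b_3,b_5,b_6$. Hence every small change of the eight values is realized by a small deformation of $C_0$, and the deformed tree is still embedded.

### (3-2) The height function

We start from a union of five tropical hyperplanes. Consider the matrix
$$(c_{lj})=\begin{pmatrix}0&9&0&2&0\\0&\frac12&-\frac12&0&0\\0&1&\frac32&\frac12&0\\0&6&9&-9&0\\0&2&0&9&-9\end{pmatrix}\qquad(1\le l\le5,\ \ 0\le j\le4).$$
For $\nu\in\Delta$, let $h_0(\nu)$ be the minimum of $\sum c_{lj}x_{lj}$ over all non-negative real matrices $(x_{lj})$ with row sums $1$ and column sums $\nu_j$. The function $h_0$ is convex and piecewise linear, and it takes rational values on $\mathcal A$.

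Consider the face of $\Delta$ on which $\nu_j=0$ for $j\notin J$. The set on which $\nu\cdot\mu+h_0(\nu)$ attains its minimum over this face is the Minkowski sum
$$\sum_{l=1}^5\operatorname{conv}\{e_j:\ j\text{ minimizes }\mu_j+c_{lj}\text{ over }J\}.\tag{3.2}$$
Here $e_0,\dots,e_4$ is the standard basis of $\mathbf R^5$.

On a two-dimensional face, the domains of linearity of $h_0$ are therefore lattice polygons with sides parallel to those of the face. So $h_0$ is affine on each standard triangle. The function $\sum\nu_j^2$ on the lattice points induces exactly the standard triangulation. It follows that
$$h=h_0+\varepsilon\textstyle\sum\nu_j^2$$
is a height function for every rational $\varepsilon>0$.

For the $k$-th leg, take $J=\{1,2,3,4\}\setminus\{i_k\}$, and let $u$ be the vertex of the leg. Table 2 lists the indices $j\in J$ which minimize $u_j+c_{lj}$.

| $k$ | $l=1$ | $l=2$ | $l=3$ | $l=4$ | $l=5$ |
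|---|---|---|---|---|---|
| 1 | **2, 4** | 2 | 4 | 3 | 4 |
| 2 | 4 | **3, 4** | 4 | 3 | 4 |
| 3 | 2 | 2 | **1, 4** | 4 | 4 |
| 4 | 2 | 2 | **2, 3** | 3 | 4 |
| 5 | 2 | **1, 2** | 1 | 3 | 2 |
| 6 | **3, 4** | 1 | 1 | 3 | 4 |
| 7 | 2 | 1 | 1 | **1, 4** | 4 |
| 8 | 2 | 1 | 1 | 3 | **1, 2** |

**Table 2.** The minimizing indices.

Each row contains exactly one tie. By (3.2), on the $k$-th leg the function $\nu\cdot u+h_0(\nu)$ has exactly two minimizers $\nu,\nu'\in\mathcal A_{i_k}$, and $\nu-\nu'=\pm m_k$.

When $h_0$ is replaced by $h$, the tie between $\nu$ and $\nu'$ requires the value of $m_k$ on the leg to change by $O(\varepsilon)$. By (3.1), a small deformation $C$ of $C_0$ meets all eight requirements. For small $\varepsilon$ the remaining strict inequalities persist. So $C$ is a tropical tree of degree two adapted to $h$, with meridians $m_1,\dots,m_8$.

### (3-3) Proof of Proposition 1.7

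**Lemma 3.1.** *Let $n,n'$ be two outgoing directions at a vertex. Fill the corresponding boundary tori of the vertex piece by solid tori with meridians $m\in n^\perp$ and $m'\in n'^\perp$. If $m\cdot n'=\pm1$ or $m'\cdot n=\pm1$, then the result is a solid torus with meridian*
$$(m\cdot n')\,m'-(m'\cdot n)\,m .$$

*Proof.* By symmetry we may assume $m\cdot n'=\pm1$. Then $m$ and the class of the circle $K_n\cap K_{n'}$ form a basis of $n^\perp$. The first filling therefore extends the circle bundle over one boundary circle of the pair of pants, and yields $T^2\times[0,1]$. The second filling yields a solid torus.

The meridian of this solid torus is a primitive element of $(n+n')^\perp$. The map from the vertex piece to $K$ shows that it vanishes in $M/(\mathbf Zm+\mathbf Zm')$. The group $(n+n')^\perp\cap(\mathbf Zm+\mathbf Zm')$ is generated by the stated vector, so the meridian is this vector up to sign. ∎

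We apply the lemma at $V_1,\dots,V_6$ in turn. The sixth column of Table 1 verifies its hypothesis at each step. Thus for $k\le7$, the part of $L(C)$ containing the first $k$ legs is a solid torus with meridian $\hat m_k$, where $\hat m_1=m_1$ and
$$\hat m_k=(\hat m_{k-1}\cdot e_{i_k})\,m_k-(m_k\cdot n_{k-1})\,\hat m_{k-1}.$$

So $L(C)$ is a union of two solid tori with meridians $\hat m_7=(-1,0,1,0)$ and $m_8=(1,-1,0,0)$. These form a basis of $e_4^\perp\subset M$. Hence $L(C)\cong S^3$. ∎

## §4. Transvections and Proofs of Theorems 1.3 and 1.4

Take $h$ and $C$ from Proposition 1.7, and let $A$ be large. Theorem 1.6 gives Lagrangian spheres $L_k\subset(X,\omega_A)$ with $T[L_k]=[L_k]+2F$.

### (4-1) A symplectic basis

**Lemma 4.1.** *The lattice $H$ has a basis $p_1,p_2,q_1,q_2$ with $\langle p_i,q_j\rangle=\delta_{ij}$ and $\langle p_1,p_2\rangle=\langle q_1,q_2\rangle=0$, such that*
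$$S=p_1,\qquad F=q_1,\qquad[L_k]=kq_1+2q_2,$$
$$Tp_1=p_1-p_2+5q_1,\qquad Tp_2=p_2-5q_1-5q_2,\qquad Tq_1=q_1,\qquad Tq_2=q_1+q_2 .$$

*Proof.* Put $D=T-1$. By Theorem 1.1, $\langle S,T^kS\rangle$ is an odd polynomial in $k$ of degree at most three, so it equals $(5k^3+25k)/6$. Therefore
$$\langle S,DS\rangle=\langle S,D^2S\rangle=\langle S,D^3S\rangle=5 .$$
In particular $D$ has a single Jordan block. Its kernel is spanned by $F$, and $D^3S=5F$.

Define $q_2=\frac15D^2S-F\in H\otimes\mathbf Q$. It is the unique vector with $Dq_2=F$ and $\langle S,q_2\rangle=0$. Hence $[L_0]=2q_2$. Since both $2q_2$ and $5q_2$ lie in $H$, so does $q_2$.

Put $p_1=S$, $q_1=F$ and $p_2=5F-DS$. The formulas for $T$ follow from the definitions. Since $TF=F$, the class $F$ is orthogonal to the image of $D$, which contains $p_2$ and $q_2$. Moreover $\langle p_1,p_2\rangle=5-5=0$, and
$$\langle p_2,q_2\rangle=-\langle TS,q_2\rangle=-\langle S,q_2-F\rangle=1 .$$
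So the four vectors span a unimodular sublattice of rank four, which must be $H$. ∎

### (4-2) Generation of the symplectic group

**Lemma 4.2.** *The elements $T$, $\tau_{p_1}$ and $\tau_{kq_1+2q_2}$ $(k=0,\pm1)$ generate $Sp(H)$.*

*Proof.* Let $G$ be the group they generate. Let $E(a,b,c)$ be the map which fixes $q_1,q_2$ and sends
$$p_1\mapsto p_1+aq_1+bq_2,\qquad p_2\mapsto p_2+bq_1+cq_2 .$$
These maps form a group isomorphic to $\mathbf Z^3$. Since $\tau_{kq_1+2q_2}=E(k^2,2k,4)$, the group $G$ contains
$$E(0,0,4),\qquad E(1,2,0),\qquad E(2,0,0).$$

The set $R=\{v\in H:\tau_v\in G\}$ is stable under $G$ and under $v\mapsto-v$. Applying $T$, $E(2,0,0)^{-2}$ and $\tau_{p_1}$ in turn, we get
$$p_1\ \mapsto\ p_1-p_2+5q_1\ \mapsto\ p_1-p_2+q_1\ \mapsto\ -p_2+q_1 .$$
Hence $p_2-q_1\in R$.

Write $[i,j]=p_2+iq_1+jq_2$. The element $E(1,2,0)$ adds $2$ to $i$, the element $E(0,0,4)$ adds $4$ to $j$, and $T[i,j]=[i+j-5,\,j-5]$. From $[-1,0]\in R$ we obtain $[-6,-5]\in R$, and hence $[0,-1]\in R$. From this we obtain $[-6,-6]\in R$, and hence $[0,-2]\in R$.

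The vectors $[0,-1]$ and $[0,-2]$ form a basis of $\mathbf Zp_2+\mathbf Zq_2$, so their transvections generate the group $SL_2(\mathbf Z)$ of this plane. Thus $R$ contains $p_2$, $q_2$ and $Tq_2=q_1+q_2$.

It follows that $G$ contains $E(0,0,1)$, $E(1,1,1)$ and $E(1,2,0)$, and therefore every $E(a,b,c)$. In particular $q_1\in R$. So $G$ contains $SL_2(\mathbf Z)\times SL_2(\mathbf Z)$, and with it the map $p_i\mapsto q_i$, $q_i\mapsto-p_i$. This map and the $E(a,b,c)$ are the classical generators of $Sp_4(\mathbf Z)$. ∎

**Remark.** Let $\mathsf q:H\to\mathbf Z/2$ be the quadratic refinement of the intersection form with $\mathsf q(q_1)=0$ and $\mathsf q(p_1)=\mathsf q(p_2)=\mathsf q(q_2)=1$. By Lemma 4.1 it is preserved by $T$. It is also preserved by each $\tau_v$ with $\mathsf q(v)=1$. The lifts of trees of degree one have classes $kq_1+q_2$, on which $\mathsf q=1$. So $\Gamma$ and the twists in such lifts lie in the stabilizer of $\mathsf q$, a subgroup of index six. The sphere $L_1$ over the conic has $\mathsf q=0$, and its twist lies outside this subgroup.

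### (4-3) Proof of Theorem 1.3

The Dehn twist in a Lagrangian sphere of class $v$ is a symplectomorphism [Se], and it acts on $H$ by $\tau_v^{\pm1}$. The element $T$ is induced by symplectic parallel transport for $\omega_A$. Lemmas 4.1 and 4.2 therefore give $\Gamma(X,\omega_A)=Sp(H)$.

The group $Sp(H)$ is transitive on primitive vectors, and the primitive class $S$ contains a Lagrangian sphere. So every primitive class contains an $\omega_A$-Lagrangian sphere. Choose spheres in the five classes $p_1,q_1,p_2,q_2,q_1+q_2$. By the last paragraph of the proof of Lemma 4.2, their transvections generate $Sp(H)$.

These five spheres and $L_0$ persist under small changes of the symplectic form. Indeed, let $\omega'$ be close to $\omega_A$. Since $H^2(S^3)=0$, on a tubular neighbourhood of a sphere we can write $\omega'-\omega_A=d\gamma$ with $\gamma$ small. Moser's argument on this neighbourhood then moves the sphere to an isotopic sphere which is Lagrangian for $\omega'$.

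Every Kähler class near $[\omega_A]$ has a Kähler representative near $\omega_A$, and any two Kähler forms in the same class are isotopic. Thus $[\omega_A]$ has an open neighbourhood in the Kähler cone such that, for every Kähler form whose class lies in it, the five classes and $2q_2$ contain Lagrangian spheres.

Let $\mathcal U$ be the set of positive multiples of the classes in these neighbourhoods, for all large $A$. For $[\omega]\in\mathcal U$, the five Dehn twists generate $Sp(H)$. Finally $[\omega_A]/A$ tends to $[\pi^*\omega_P]$, which proves the last assertion. ∎

### (4-4) Proof of Theorem 1.4

1) For $[\omega]\in\mathcal U$, the classes $q_2$ and $2q_2$ contain Lagrangian spheres by (4-3). By Theorem 1.3, some symplectomorphism carries $q_2$ to $v$. It carries these spheres to spheres of classes $v$ and $2v$.

2) The class $2v$ is not primitive, so it does not lie in $\pm\Gamma\cdot S$. Suppose that $v\in\pm\Gamma\cdot S$. Then $\tau_v\in\Gamma$, and $v\in\ker(T-1)^2=\mathbf Zq_1+\mathbf Zq_2$.

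If $v=\pm q_1$, then $\tau_v$ commutes with $T$. No non-trivial power of $T$ is a power of $\tau_v$, so these two elements generate $\mathbf Z^2$. If $v\ne\pm q_1$, then $v$ and $Tv$ are independent and orthogonal, so $\tau_v$ and $T\tau_vT^{-1}=\tau_{Tv}$ generate $\mathbf Z^2$.

In both cases $\Gamma$ contains $\mathbf Z^2$. This is impossible, because $\Gamma\cong\mathbf Z*\mathbf Z/5$ by Theorem 1.1, and abelian subgroups of this free product are cyclic by Kurosh's theorem. ∎
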